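\documentclass[journal]{IEEEtran}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Clin}{C_{\mathrm{lin}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\myqed}{\hfill $\blacktriangle$}

\begin{document}

\title{Uncomputability of the Linear Zero-Error\\ Capacity of Memoryless Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the largest rate at which linear codes can detect all errors
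of a memoryless channel with a given finite set of additive error patterns.
In graph-theoretic terms, this is the logarithm of the subgroup Shannon capacity
of a Cayley graph on $\F_2^m$, and it is also a zero-error-correction capacity.
It is shown that no algorithm can approximate this quantity to within any fixed
number of bits.
Consequently, the block length that linear codes need in order to approach their
capacity has no computable bound, and no hierarchy of computable converse bounds
converges to it.
The proof turns the subgroup tests of Bowen, Chapman, Lubotzky, and Vidick into
packet channels.
Its main part is a converse showing that a linear code of nearly the intended
rate, of any length, can exist only if some finite system of permutations nearly
passes the test.
The computability of the capacity of unrestricted codes remains open.
\end{abstract}


\section{Introduction and preliminaries}

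Many channels whose zero-error capacity is known have optimal codes with a group
structure.
The optimal code for the pentagon is a line in $\mathbb{Z}_5^2$
\cite{shannon, lovasz}.
For shift channels, Kova\v{c}evi\'c, Stojakovi\'c, and Tan \cite{kst} obtained
optimal error-correcting codes by intersecting the input space with a lattice,
and capacity-achieving error-detecting codes by a further intersection with a
hyperplane.
It is natural to ask how far such results can be taken.
Whether the zero-error capacity of a general memoryless channel can be computed
from its confusability graph is a well-known open problem \cite{boche, meiburg},
but one might hope that at least the best rate of group codes can always be
found.

We show that it cannot, even approximately, and even for binary linear codes
(Theorem \ref{thm:main}).
The channels used have no memory, no cost constraint, and no real parameters.
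The rest of this section introduces the model and reviews earlier work.
Section \ref{sec:constr} associates channels with a Turing machine and gives a
good code when the machine halts.
Section \ref{sec:converse} bounds the size of every linear code when it does not.
The main theorem is deduced in Section \ref{sec:main}, and Section
\ref{sec:concl} describes what remains open.
Two combinatorial lemmas are proved in the Appendix.

\subsection{The Model}

A channel is specified by an \emph{error set} $\E \subseteq \F_2^m$ with
$0 \in \E$.
On input $(x_1,\ldots,x_n) \in (\F_2^m)^n$ it may output any sequence
$(x_1+e_1,\ldots,x_n+e_n)$ with all $e_i \in \E$.
In our construction a symbol will be a frame of packets, and membership in $\E$
will depend only on which packets are corrupted.

\subsection{Linear Zero-Error Codes and Their Capacity}

A linear code of length $n$ is an $\F_2$-subspace, or equivalently a subgroup,
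$\C \subseteq (\F_2^m)^n$.
It detects every error if and only if $\C \cap \E^n = \{0\}$, in which case we
call it \emph{zero-error}.
The \emph{linear zero-error capacity} is
\begin{equation}
  \Clin(\E) = \sup \Big\{ \tfrac1n \dim \C \; : \;
     n \geq 1, \ \C \cap \E^n = \{0\} \Big\} .
\end{equation}

\begin{remark}[Error correction]
Let $G$ be the Cayley graph on $\F_2^m$ in which distinct $x, x'$ are adjacent
when $x + x' \in \E$.
It is the confusability graph of the channel that maps $x$ to one of the sets
$\{x, x+e\}$, $e \in \E$.
The codes above are exactly the linear codes that \emph{correct} all errors of
this channel, and $2^{\Clin(\E)}$ is the subgroup Shannon capacity
$\Theta_{\mathrm{grp}}(G)$ of \cite{bpz}.
\myqed
\end{remark}

\begin{remark}[Shifts]
Suppose that a frame consists of $m$ particles with integer positions, and that
the channel shifts by $\pm 1$ exactly the particles in the support of some
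$e \in \E$.
A lattice $\Lambda$ with
$2\mathbb{Z}^{mn} \subseteq \Lambda \subseteq \mathbb{Z}^{mn}$ detects all such
shifts if and only if its reduction modulo $2$ is zero-error.
The best density per frame of such lattice codes is therefore $2^{\Clin(\E)-m}$.
\myqed
\end{remark}

\subsection{Previous Work}

The linear Shannon capacity of Cayley graphs was studied by Guruswami and
Riazanov \cite{gr}, and the subgroup version used here by Buys, Polak, and
Zuiddam \cite{bpz}.
These works give bounds and constructions.
For unrestricted codes, Alon and Lubetzky \cite{al} showed that codes of any
fixed length may be far from capacity; see \cite{chen} for recent improvements.
Boche and Deppe \cite{boche} proved that the zero-error capacity is not
computable from real transition probabilities, which is a different question
from computing it from a graph.

Approximating the ordinary capacity is undecidable for channels with memory
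\cite{elkouss}, and exact solvability is undecidable for multilinear matroid
representations \cite{ky} and for network coding \cite{li}.
Our source of undecidability is the work of Bowen, Chapman, Lubotzky, and Vidick
\cite{bclv, bcv}, which builds on \cite{mip}.
Tests of the same kind were recently used by Xiao \cite{xiao} to prove that the
quantum capacity is uncomputable, by an entropy argument.
We know of no earlier undecidability result for $\Clin$.

Our codes extend the classical diagonal code in the product of a graph and its
complement \cite{lovasz}.
The converse uses Rado's theorem \cite{rado}, Haxell's alternating-tree method
\cite{haxell}, and a Chevalley--Warning argument (see \cite{alon}).


\section{Construction of the channels}
\label{sec:constr}

We first restate the result of \cite{bclv, bcv} as a problem of gluing tiles, and
then associate an error set with each tile.

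\subsection{Reduction to a Gluing Problem}

A \emph{test} consists of a finite set $S$, a finite nonempty set $\W$ of
nonempty words in the letters $s, s^{-1}$ ($s \in S$), and a family
$\mathcal{A}$ of subsets of $\W$.
An \emph{action} assigns to each $s \in S$ a permutation $x \mapsto xs$ of a
finite nonempty set $U$.
A point $x$ \emph{passes} if $\{w \in \W : xw = x\} \in \mathcal{A}$, and
\emph{fails} otherwise.

\begin{theorem}[\cite{bclv, bcv}]
\label{thm:bclv}
There is an algorithm which, given a Turing machine, outputs a test and a
rational $\delta > 0$ with the following properties.
If the machine halts, there is an action in which every point passes.
If it does not halt, then in every action at least $8\delta|U|$ points fail.
\end{theorem}

In \cite{bclv} a test is a distribution on finitely many conditions of this form;
the version above is obtained by taking their conjunction.
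Fix a machine, its test, and $\delta$.
We may assume $\mathcal{A} \neq \emptyset$, since otherwise the machine is known
not to halt.
Let $L$ be the total length of the words in $\W$.

A \emph{type} $\tau$ consists of a color $\chi$ and colors $\chi(w,i)$, for
$w \in \W$ and $0 \leq i \leq |w|$, all from $\{1,\ldots,2|\W|+1\}$, such that
$\chi(w,0) = \chi$ and
\[
  \Fix(\tau) := \{ w : \chi(w,|w|) = \chi \} \in \mathcal{A} .
\]
A \emph{tile} of type $\tau$ has a \emph{corner} $(w,i)$ of color $\chi(w,i)$ for
each such pair, except that $(w,0)$ and $(w,|w|)$ are one and the same corner
when $w \in \Fix(\tau)$.

For each $s \in S$ the tile has two \emph{sides}, $(s,+)$ and $(s,-)$.
They have the same list of $20L$ \emph{slots}, and each slot of a side exposes
one corner:
\begin{itemize}
\item
If the $i$'th letter of $w$ is $s$, one slot exposes $(w,i-1)$ on the side
$(s,+)$ and $(w,i)$ on the side $(s,-)$.
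If that letter is $s^{-1}$, the same holds with the two signs interchanged.
\item
Each of the remaining slots, at least $19L$ per side, exposes a new
\emph{private} corner of its own.
\end{itemize}
Every corner is thus exposed once or twice.
The \emph{key} of a side consists of $s$ and the colors that it exposes, slot by
slot.

An \emph{assembly} is a finite set $U$ of tiles together with a partial matching
of their sides, in which matched sides have equal keys and opposite signs.
Two sides of the same tile may be matched.
Corners exposed in the same slot of two matched sides are glued, and the
resulting equivalence classes of corners are called \emph{wires}.
Put
\[
  r = |\W| + 20L|S| - L .
\]

\begin{lemma}
\label{lem:glue}
\leavevmode
\begin{itemize}
\item[(a)]
If the machine halts, there is a nonempty assembly with all sides matched and
exactly $r|U|$ wires.
\item[(b)]
If it does not halt, every assembly with $u$ unmatched sides has at most
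$(r - 4\delta)|U| + 11Lu$ wires.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
Consider any action on a set $U$ of tiles, and match the side $(s,+)$ of $x$ with
the side $(s,-)$ of $xs$, disregarding keys.
The private corners form $(20L|S| - L)|U|$ wires.
For each $w$, the gluing produces a path from the corner $(w,0)$ of each tile $x$
to the corner $(w,|w|)$ of $xw$.
These $|U|$ paths cover the corners belonging to $w$.
They are disjoint, except that the paths starting at $x$ and $xw^{-1}$ are joined
when $w \in \Fix(x)$.
Let $f$ be the number of tiles $x$ such that $xw \neq x$ for some
$w \in \Fix(x)$.
At least $f$ paths then lie in wires containing two or more paths.
Hence there are at most $r|U| - f/2$ wires, and exactly $r|U|$ if $f = 0$.

(a) Take an action in which every point passes.
The graph joining $x$ to $xw$ whenever these differ has maximum degree at most
$2|\W|$, so it has a proper coloring $\chi$ with $2|\W|+1$ colors.
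For $w = a_1 \cdots a_\ell$, give the corner $(w,i)$ of $x$ the color
$\chi(x(a_1 \cdots a_i)^{-1})$.
Matched sides then have equal keys,
$\Fix(x) = \{w : xw = x\} \in \mathcal{A}$, and $f = 0$.

(b) Complete the matching to an action by adding $u/2$ pairs, disregarding keys.
This reduces the number of wires by at most $10Lu$.
A failing tile $x$ not counted by $f$ has a word $w \notin \Fix(x)$ with
$xw = x$.
The corresponding path has ends of different colors, so it crosses an added pair.
Each pair is crossed by at most $L$ paths, and therefore
$f \geq 8\delta|U| - Lu/2$.
The original assembly thus has at most
$r|U| - 4\delta|U| + Lu/4 + 10Lu$ wires.
\end{IEEEproof}

\subsection{The Error Sets}

The mechanism is already visible in the following case.

\begin{example}
Let $\psi$ be an integer-valued function on $\F_2^m$ with $\psi(0) = 0$.
Suppose that the nonzero errors are those with $\psi(e) > 0$ in one frame, and
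those with $\psi(e) < 0$ in a second frame.
The repetition code $\{(x,x)\}$ then detects every error, whatever $\psi$ is.
We shall use one function of this kind for each key, chosen so that linear codes
have essentially no other way to obtain such a cancellation.
\myqed
\end{example}

Define the constants
\begin{align*}
  D &= \lceil 160 L|S|/\delta \rceil , & d &= 8D^2 + 2 , \\
  c_0 &= 2^{-4D-1}/D , & c &= c_0/(8dD^3) .
\end{align*}
A \emph{label} is a pair $(\kappa, j)$, where $\kappa$ is a key and
$1 \leq j \leq 2D$.
Let $\Omega$ be a set of $h$ \emph{positions}.
A \emph{term} is an element of $\Omega^d$ together with a label.
For a directed graph $\Gamma$ on $\Omega$, with loops allowed, $\Gamma(\omega)$
denotes the set of out-neighbors of $\omega$.

\begin{lemma}
\label{lem:terms}
For all sufficiently large $h$ there is a list of terms with the following
properties.
\begin{itemize}
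\item[(T1)]
Each position occurs in at most $\sqrt{h}$ terms.
\item[(T2)]
Let $A_1,\ldots,A_d \subseteq \Omega$ have size at least $ch$, and let $\Gamma$
have all in- and out-degrees at most $32D^3$.
Then every label is carried by a term
$(\omega_1,\ldots,\omega_d) \in A_1 \times \cdots \times A_d$ such that the sets
$\Gamma(\omega_i)$ are pairwise disjoint and no other term of the list meets both
$\Gamma(\omega_1)$ and $\Gamma(\omega_2)$.
\end{itemize}
\end{lemma}

The proof is in the Appendix.
Fix an integer $k$ and such a list, with
$\Omega = \{1,\ldots,20L\} \times \{1,\ldots,k\}$ and
\begin{equation}
\label{eq:h}
  h = 20Lk > \big( 104\, d^2 D^4 / c_0 \big)^2 .
\end{equation}
Both can be found by exhaustive search.

Replace each corner by $k$ \emph{packets} of $D$ bits.
For a side $t$ and a position $\omega = (i,i')$, let $t(\omega)$ be the
$i'$'th packet of the corner exposed in slot $i$.
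Each packet equals $t(\omega)$ for one or two pairs $(t,\omega)$.
A tile therefore has at most $z = 2|S|h$ packets, and by the choice of $D$,
\begin{equation}
\label{eq:z}
  4z \leq \delta k D .
\end{equation}

Given contents for the packets, let $u_p \in \F_2$ be $1$ if the packet $p$ is
nonzero and $0$ otherwise.
The set of nonzero packets is the \emph{support}.
For a side $t$ with key $\kappa$, define
\begin{equation}
  \phi_{t,j} = \sum_{(\omega_1,\ldots,\omega_d)}
     u_{t(\omega_1)} \cdots u_{t(\omega_d)} \ \in \F_2 ,
\end{equation}
the sum being over the terms with label $(\kappa,j)$, and let
\[
  \psi_t = \big|\{ j \leq D : \phi_{t,j} = 1 \}\big|
         - \big|\{ j > D : \phi_{t,j} = 1 \}\big| .
\]
The \emph{balance} of a tile is $\sum_t \sgn(t)\, \psi_t$, summed over its sides.
The zero vector has balance $0$.
The error set $\E_\tau$ of a tile of type $\tau$ consists of the zero vector and
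all vectors of positive balance.

\subsection{Codes in the Halting Case}

A linear code \emph{on} a set $U$ of tiles is a subspace of the space of contents
of their packets.
It is zero-error if none of its nonzero words lies in
$\prod_{x \in U} \E_{\tau(x)}$.

\begin{proposition}
\label{prop:code}
If the machine halts, there is a zero-error linear code of dimension $rkD|U|$ on
some nonempty set $U$ of tiles.
\end{proposition}
\begin{IEEEproof}
Take the assembly from Lemma \ref{lem:glue}(a), and require all corners of a wire
to have the same content.
This code has the stated dimension.
In any codeword, matched sides have equal values of $\psi$ and opposite signs, so
the balances sum to zero.
In a nonzero element of $\prod_x \E_{\tau(x)}$ their sum is positive.
\end{IEEEproof}


\section{Upper bound in the non-halting case}
\label{sec:converse}

Throughout this section the machine does not halt.
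We show that a linear code of dimension greater than $(r-\delta)kD|U|$ contains a
nonzero error pattern.
The idea is to shorten the code until any two sides either always have the same
support or can be controlled separately.
Lemma \ref{lem:glue}(b) then leaves enough freedom to make every remaining
balance positive.

\subsection{Reduction to Polymatroids}

Let $E$ be the set of packets of a set $U$ of tiles.
A \emph{polymatroid} will mean a nondecreasing submodular function
$g : 2^E \to \mathbb{Z}$ with $g(\emptyset) = 0$ and $g(p) \leq D$ for every
packet $p$.
We write $X + p$ for $X \cup \{p\}$, and
\[
  g(Y|X) = g(X \cup Y) - g(X), \quad \cl(X) = \{ p : g(p|X) = 0 \} .
\]
A \emph{flat} is a set $F$ with $\cl(F) = F$.
We call $g$ \emph{safe} if there is no flat $F \neq E$ such that
$E \setminus F$ is the support of an element of $\prod_x \E_{\tau(x)}$.

\begin{lemma}
\label{lem:poly}
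If $\C$ is a zero-error linear code on $U$, there is a safe polymatroid with
$g(E) \geq \dim \C - |E|$.
\end{lemma}
\begin{IEEEproof}
Let $\rho(X)$ be the dimension of the projection of $\C$ on $X$, and put
\[
  f(X) = \min_{Y \supseteq X} \big( \rho(Y) - |Y| \big), \qquad
  g = f - f(\emptyset) .
\]
The function $f$ is nondecreasing.
It is submodular, as one sees by taking the union and intersection of two
minimizers.
Also $g(p) \leq D$, and $g(E) \geq \dim\C - |E|$ because $f(\emptyset) \leq 0$.

Let $F$ be a flat.
A minimizer $Y$ in the definition of $f(F)$ has $f(Y) = f(F)$, so $Y = F$.
Consequently $\rho(F \cup X) - \rho(F) \geq |X|$ for all
$X \subseteq E \setminus F$.
The left side is the rank of the bits of $X$, regarded as linear forms on the
subcode of words vanishing on $F$.
Rado's theorem \cite{rado} states that finite sets of vectors have linearly
independent representatives whenever any $i$ of the sets together have rank at
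least $i$.
We can thus choose one bit from each packet outside $F$ so that these forms are
independent.
Some word of the subcode has all chosen bits equal to $1$, and its support is
exactly $E \setminus F$.
Since the error sets depend only on supports, $g$ is safe.
\end{IEEEproof}

\subsection{Structure of a Minimal Counterexample}

Fix a polymatroid $g$.
A packet is \emph{dead} if $g(p) = 0$, and \emph{live} otherwise.
Let $\dn p$ be the set of live packets in $\cl(p)$.
A live packet $p$ is \emph{disturbed} by a set $X$ if $g(p|X) < g(p)$ or
$\cl(X+p) \neq \cl(X) \cup \cl(p)$.
A position $\omega$ of a side $t$ is live if $t(\omega)$ is live.
A side is live if it has a live position, and dead otherwise.

Write $p \equiv q$ if $\cl(p) = \cl(q)$.
Two sides $t, t'$ are \emph{twins} if they have the same key and
$t(\omega) \equiv t'(\omega)$ for all $\omega$.
This is an equivalence relation, and twins have the same value of $\psi$ whenever
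the support is the complement of a flat.
For $U' \subseteq U$, let $\lambda(U')$ be the number of live sides of tiles in
$U'$ that have no twin of the opposite sign in $U'$.

\begin{lemma}
\label{lem:clean}
Suppose that some safe polymatroid satisfies $g(E) > (r - 2\delta)kD|U|$.
Then there is a safe polymatroid, on a nonempty set of tiles, with the following
properties.
\begin{itemize}
\item[(P1)]
$|\dn p| < D$ for all $p$, and each packet belongs to $\dn p$ for fewer than $2D$
packets $p$.
\item[(P2)]
Every set $X$ disturbs at most $2D^3|X|$ packets.
\item[(P3)]
A live side has more than $h/D$ live positions.
If two live sides $t,t'$ have the same key and are not twins, then
$t(\omega) \not\equiv t'(\omega)$ for more than $h/D$ positions.
\item[(P4)]
A class of live twins has at most two members.
\item[(P5)]
$D\lambda(U') \geq |U'|$ for every set $U'$ of its tiles.
\end{itemize}
\end{lemma}
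\begin{IEEEproof}
Let $\mu$ be the number of dead sides and $\nu$ the number of classes of live
twins.
Define
\begin{align*}
  \pi(p) &= 1 - \frac{g(p)}{D} + \mathbf{1}\{p \text{ dead}\}
            + \frac{\min\{|\dn p|, D\}}{2D^2} , \\
  B &= \sum_p \pi(p) + 2h \big( 2|S||U| - \nu \big) + 7LkD\mu , \\
  \Phi &= g(E) - (r - 2\delta)kD|U| + B .
\end{align*}
We have $0 \leq \pi(p) \leq 2$ and $B \geq 0$, so some safe polymatroid has
$\Phi > 0$.
Choose one with $|U|$ minimal and, subject to this, with $g(E)$ minimal.
The set $U$ is nonempty, since $\Phi = 0$ otherwise.

\emph{Contracting} $X$ means replacing $g$ by $g(\cdot|X)$.
The flats of the new polymatroid are the old flats containing $X$, so it is safe.
Under contraction, $\mu$ cannot decrease and $\nu$ cannot increase.
If $g(p)$ drops by $i \geq 1$, then $\pi(p)$ grows by at least $i/(2D)$, and by
an additional $1$ if $p$ dies.
If $g(p)$ does not drop, then $\dn p$ loses no element, because
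$q \in \dn p \cap \cl(X)$ would give $g(p|X) \leq g(p|q) = g(p) - g(q)$.
Thus no summand of $B$ decreases.
By minimality,
\begin{equation}
\label{eq:min}
  \text{$B$ grows by less than $g(X)$ whenever $g(X) > 0$.}
\end{equation}

Contracting a live packet $p$ increases $B$ by at least $|\dn p|$.
Contracting a live packet $q$ increases $\pi(p)$ by at least $g(q)/(2D)$ for each
$p$ with $q \in \dn p$.
So \eqref{eq:min} gives (P1).
If $p$ is disturbed by $X$, contracting $X$ lowers $g(p)$ or enlarges $\dn p$.
In view of (P1), $\pi(p)$ then grows by at least $1/(2D^2)$.
As $g(X) \leq D|X|$, this proves (P2).

If (P3) fails, contract the packets in the live positions of the offending side,
or those in the inequivalent positions of the two offending sides.
Then $0 < g(X) \leq 2h$ and $\nu$ decreases, contrary to \eqref{eq:min}.
If (P4) fails, contract all packets of one of three live twins.
Then $g(X) \leq hD = 20LkD$ while $\mu$ grows by at least $3$, again contrary to
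\eqref{eq:min}.

For (P5), let $U' \neq \emptyset$ have packet set $X$ and $\mu'$ dead sides, and
write $\lambda = \lambda(U')$.
By (P4), matching live twins of opposite signs makes $U'$ an assembly with
$\mu' + \lambda$ unmatched sides.
Corresponding packets in the corners of a wire are equivalent, so the packets of
a wire have rank at most $kD$.
The private corners of dead sides form at least $19L\mu'$ wires of rank zero.
By Lemma \ref{lem:glue}(b),
\[
  g(X) \leq kD \big[ (r - 4\delta)|U'| + 11L\lambda - 8L\mu' \big] .
\]
Contract $X$ and delete the tiles of $U'$.
The result is safe, and $B$ has decreased by at most $4z|U'| + 7LkD\mu'$.
By \eqref{eq:z}, the change in $\Phi$ is at least
$kD(\delta|U'| - 11L\lambda)$.
This change is negative by the minimality of $|U|$, so
$\lambda > \delta|U'|/(11L) \geq |U'|/D$.
\end{IEEEproof}

\subsection{Control of the Sides}

Next we show that, apart from the equalities between twins, the values
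$\phi_{t,j}$ of the live sides can be prescribed arbitrarily.
The following hypergraph form of Haxell's argument \cite{haxell}, proved in the
Appendix, makes this possible for any number of tiles.

\begin{lemma}
\label{lem:haxell}
Let $(O_i)_{i \in I}$ be finitely many disjoint finite sets of \emph{options}.
Let $\K$ be a nonempty family of sets of options, closed under taking subsets.
Suppose that for every nonempty $J \subseteq I$ and every set $Q$ of at most
$2|J|$ options there is $o \in \bigcup_{i \in J} O_i \setminus Q$ such that
$Y + o \in \K$ for all $Y \subseteq Q$ with $Y \in \K$.
Then some member of $\K$ has exactly one option from each $O_i$.
\end{lemma}

Call a set $P$ of live packets \emph{free} if the sets $\dn p$, $p \in P$, are
pairwise disjoint and
$\cl(Y) = \cl(\emptyset) \cup \bigcup_{p \in Y} \dn p$ for every $Y \subseteq P$.

\begin{lemma}
\label{lem:free}
If $P \subseteq X$ is free and the live packet $p$ is not disturbed by $X$, then
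$P + p$ is free.
\end{lemma}
\begin{IEEEproof}
Let $Y \subseteq P$ and $q \in \cl(Y+p) \cap \cl(X)$.
Then
\[
  g(q|Y) = g(p|Y) - g(p|Y+q) \leq g(p) - g(p|X) = 0 .
\]
Taking $Y = \emptyset$ shows that $\dn p$ is disjoint from $\cl(X)$.
Since $\cl(Y+p) \subseteq \cl(X) \cup \cl(p)$, we also get
$\cl(Y+p) = \cl(Y) \cup \cl(p)$.
\end{IEEEproof}

\begin{proposition}
\label{prop:control}
Let $g$ satisfy (P1)--(P3), and let $\T$ contain one side from each class of live
twins.
For any bits $\beta_{t,j}$ ($t \in \T$, $1 \leq j \leq 2D$) there is a flat $F$
such that the support $E \setminus F$ gives $\phi_{t,j} = \beta_{t,j}$ for all
$t,j$.
\end{proposition}
\begin{IEEEproof}
We select one term for each pair $(t,j)$ and use its packets as variables.

\emph{Step 1: admissible terms.}
Let $v(p) = g(p)$ for live packets and $v(p) = D+1$ for dead ones.
Define the height of a side by $H(t) = \sum_\omega v(t(\omega))$.

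Fix $t \in \T$, and let $\ell > h/D$ be the number of its live positions.
For a live position $\omega$, let $N(\omega)$ be the set of sides in $\T$ that
have a packet in $\dn t(\omega)$.
Then $|N(\omega)| \leq 2D$.
Call $t'$ \emph{close} to $t$ if it belongs to $N(\omega)$ for at least
$\ell/(4D)$ live positions.
There are at most $8D^2$ close sides, and $t$ is one of them.
We claim that there are sets $Z_{t,1},\ldots,Z_{t,d}$ of live positions of $t$,
each of size at least $c_0 h$, such that:
\begin{itemize}
\item[(a)]
If $\omega_1 \in Z_{t,1}$ and $\omega_2 \in Z_{t,2}$, all sides in
$N(\omega_1) \cap N(\omega_2)$ are close.
\item[(b)]
If $t' \neq t$ is close, has the same key as $t$, and $H(t') \geq H(t)$, then for
some $i$ we have $t'(\omega) \notin \dn t(\omega)$ for all $\omega \in Z_{t,i}$.
\end{itemize}
For (a), note that for at least $\ell^2/2$ ordered pairs of live positions the
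set $N(\omega_1) \cap N(\omega_2)$ contains only close sides.
Color the other sides red or blue at random.
Let $Z_{t,1}$ consist of the positions with no blue side in $N(\omega)$, and
$Z_{t,2}$ of those with no red side.
The expectation of $|Z_{t,1}||Z_{t,2}|$ is at least $2^{-4D-1}\ell^2$, so for
some coloring both sets have size at least $2^{-4D-1}\ell \geq c_0 h$.

For (b), let $Z$ be the set of live positions of $t$ with
$t'(\omega) \notin \dn t(\omega)$.
Outside $Z$ we have $v(t'(\omega)) \leq v(t(\omega))$, with equality only if
$t'(\omega) \equiv t(\omega)$.
By (P3),
\[
  0 \leq H(t') - H(t) \leq D|Z| - \big( h/D - |Z| \big) ,
\]
so $|Z| \geq h/(D(D+1)) \geq c_0 h$.
Use one index $i \geq 3$ for each such $t'$, and let any remaining $Z_{t,i}$
consist of all live positions.
This proves the claim.

Let $\Gamma_t$ have an arc $\omega \to \omega'$ whenever
$t'(\omega') \in \dn t(\omega)$ for some side $t'$ close to $t$.
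Every live position has a loop.
By (P1), the out-degrees are at most $2D$ and the in-degrees at most
$8D^2 \cdot 2D \cdot 2$.
An \emph{option} for the index $(t,j)$ is a term
$(\omega_1,\ldots,\omega_d) \in \prod_i Z_{t,i}$, labeled by the key of $t$ and
by $j$, which satisfies the conclusion of (T2) for $\Gamma_t$.
Its packets $t(\omega_1),\ldots,t(\omega_d)$ are distinct, since the sets
$\Gamma_t(\omega_i)$ are disjoint.
Options for different indices are regarded as different.

\emph{Step 2: simultaneous selection.}
Call live packets $p, p'$ \emph{neighbors} if, for some side $t'$ and some term
$(\omega_1,\ldots,\omega_d)$, both $\dn p$ and $\dn p'$ meet
$\{t'(\omega_1),\ldots,t'(\omega_d)\}$.
A packet of an option is its own neighbor.
By (P1) and (T1), a packet has at most $4dD^2\sqrt{h}$ neighbors.
Let $\K$ consist of the sets of options whose packets together form a free set,
and in which packets of different options are never neighbors.

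We verify the hypothesis of Lemma \ref{lem:haxell}.
Suppose that $J$ involves $n_J$ sides, and let $X$ be the set of packets of $Q$.
Then $|X| \leq 4dDn_J$.
Start with $A = \emptyset$, and with $A_{t,i} = \emptyset$ for each of these
sides $t$ and each $i$.
Repeat the following as long as possible: choose $(t,i)$ with $|A_{t,i}| < ch$
and a position $\omega \in Z_{t,i}$ whose packet is neither disturbed by
$X \cup A$ nor a neighbor of a packet in $X$, and add $\omega$ to $A_{t,i}$ and
$t(\omega)$ to $A$.
No packet is added twice, since the packets of $X \cup A$ are disturbed by it.

At the end $|A| \leq d(ch+1)n_J$.
By (P2) and \eqref{eq:h}, the number of packets that are disturbed by $X \cup A$
or are neighbors of a packet in $X$ is at most
\begin{multline*}
  2D^3 \big( |X| + |A| \big) + 4dD^2\sqrt{h}\,|X| \\
  \leq \big( c_0 h/4 + 26 d^2 D^4 \sqrt{h} \big) n_J < c_0 h n_J / 2 .
\end{multline*}
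If each of the $n_J$ sides had an index $i$ with $|A_{t,i}| < ch$, then all
packets in the corresponding sets $Z_{t,i}$ would be of this kind.
There are at least $c_0 h n_J/2$ such packets, which is too many.
So some side $t$ has $|A_{t,i}| \geq ch$ for all $i$.
Choose $j$ with $(t,j) \in J$.
By (T2) there is an option $o$ for $(t,j)$ in $\prod_i A_{t,i}$.
Its packets have no neighbors in $X$, and in particular $o \notin Q$.
Applying Lemma \ref{lem:free} to them in the order in which they entered $A$
shows that $Y + o \in \K$ for every $Y \subseteq Q$ in $\K$.

Lemma \ref{lem:haxell} now gives a member of $\K$ with one option for every
index.
Let $P$ be the set of its packets, so that $|P|$ is $d$ times the number of
indices.

\emph{Step 3: solving the equations.}
Since $P$ is free, each $\xi \in \F_2^P$ determines a flat
\[
  F(\xi) = \cl(\emptyset) \cup \bigcup_{p \,:\, \xi_p = 0} \dn p .
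\]
On its complement, $u_q = 0$ for dead $q$, $u_q = \xi_p$ for $q \in \dn p$ with
$p \in P$, and $u_q = 1$ otherwise.
After reduction by $\xi_p^2 = \xi_p$, each $\phi_{t,j}$ is a multilinear
polynomial in $\xi$ of degree at most $d$.
Let $M_{t,j}$ be the product of the variables of the option selected for $(t,j)$.

Suppose that a term of $\phi_{t',j'}$, $t' \in \T$, produces a monomial of degree
$d$.
Its packets lie in the sets $\dn p$ of $d$ distinct packets $p \in P$.
These are pairwise neighbors, so they are the packets of a single option
$(\omega_1,\ldots,\omega_d)$, selected for some $(t,j)$.
By (a), $t'$ is close to $t$.
The term therefore meets $\Gamma_t(\omega_1)$ and $\Gamma_t(\omega_2)$, so it is
the very term of the option.
In particular, $t'$ has the key of $t$, and $j' = j$.
Each $t'(\omega_i)$ lies in some $\dn t(\omega_{i'})$, whence
$\omega_i \in \Gamma_t(\omega_i) \cap \Gamma_t(\omega_{i'})$ and $i' = i$.
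By (b), either $t' = t$ or $H(t') < H(t)$.

It follows that the part of degree $d$ of $\phi_{t',j}$ is $M_{t',j}$ plus some
of the monomials $M_{t,j}$ with $H(t) > H(t')$.
The polynomial
\[
  \prod_{t,j} \big( \phi_{t,j} + \beta_{t,j} + 1 \big)
\]
has degree at most $|P|$.
Its coefficient of $\prod_{p \in P} \xi_p$ is the permanent of a triangular
matrix with unit diagonal, namely $1$.
Every other monomial omits a variable and sums to zero over $\F_2^P$.
Hence the polynomial equals $1$ at some $\xi$, and $F(\xi)$ is the required flat.
\end{IEEEproof}

\subsection{The Bound}

\begin{proposition}
\label{prop:converse}
If the machine does not halt, every zero-error linear code on a set $U$ of tiles
has dimension at most $(r - \delta)kD|U|$.
\end{proposition}
\begin{IEEEproof}
Otherwise, Lemma \ref{lem:poly} and \eqref{eq:z} give a safe polymatroid with
$g(E) > (r-2\delta)kD|U|$.
Replace $g$ and $U$ by those provided by Lemma \ref{lem:clean}.

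Form an undirected network on $U$ and one additional source vertex.
Each class consisting of two live twins of opposite signs gives an edge between
their tiles.
Every other live side gives an edge between its tile and the source.
All edges have capacity $D$.
Exactly $\lambda(U')$ edges leave a set $U' \subseteq U$.
By (P5) and the max-flow min-cut theorem, there is an integer flow from the
source that delivers one unit to every tile.

To a class of two opposite sides, assign the net flow along its edge into the
tile of its positive side, or $0$ if the edge is a loop.
By (P4), the sides of any other class have a common sign; assign to that class
$D$ times this sign.
All assigned numbers are integers in $[-D,D]$.
By Proposition \ref{prop:control}, there is a flat $F$ on whose complement every
live side has the value of $\psi$ assigned to its class.
Dead sides have $\psi = 0$.
The balance of each tile is then at least its net inflow, which is $1$.
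Thus $E \setminus F$ is the support of a nonzero error pattern, and $g$ is not
safe, a contradiction.
\end{IEEEproof}


\section{Uncomputability of the capacity}
\label{sec:main}

It remains to combine tiles of different types into a single channel symbol.

\begin{theorem}
\label{thm:main}
There is an algorithm which, given a Turing machine and a positive integer $K$,
outputs a rational number $a$ and finitely many error sets such that:
\begin{itemize}
\item[(a)]
If the machine halts, at least one of them has $\Clin \geq a + K$.
\item[(b)]
If it does not halt, all of them have $\Clin \leq a$.
\end{itemize}
\end{theorem}
\begin{IEEEproof}
Let $n_0$ be the number of types, and put
\[
  n_1 = n_0 + \lceil (rn_0 + K)/\delta \rceil , \qquad a = (r - \delta)kDn_1 .
\]
Output the sets $\E_{\tau_1} \times \cdots \times \E_{\tau_{n_1}}$ for all
sequences of $n_1$ types.
A code of length $n$ for such a channel is a code on $nn_1$ tiles, so (b) follows
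from Proposition \ref{prop:converse}.

For (a), take the code of Proposition \ref{prop:code}, and suppose that $U$ has
$n_\tau$ tiles of type $\tau$.
The numbers $\lceil (n_1 - n_0)n_\tau/|U| \rceil$ sum to at most $n_1$, so one of
the sequences contains at least that many copies of each type.
In $|U|$ uses of this channel we can place $n_1 - n_0$ independent copies of the
code, setting all unused tiles to zero.
The resulting code is zero-error, and its rate is $(n_1 - n_0)rkD \geq a + K$.
\end{IEEEproof}

\begin{corollary}
Let $K$ be any positive integer.
\begin{itemize}
\item[(a)]
No algorithm computes $\Clin(\E)$ to within $K$ bits for all $\E$.
Equivalently, the subgroup Shannon capacity of Cayley graphs on $\F_2^m$ cannot
be approximated within any constant factor.
\item[(b)]
There is no computable function $n(m)$ such that every $\E \subseteq \F_2^m$ has
a zero-error linear code of length at most $n(m)$ and rate at least
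$\Clin(\E) - K$.
\item[(c)]
No algorithm produces, for every $\E$, a sequence of upper bounds on $\Clin(\E)$
whose infimum is at most $\Clin(\E) + K$.
\end{itemize}
\end{corollary}
\begin{IEEEproof}
An algorithm as in (a), together with Theorem \ref{thm:main} for the gap $2K+1$,
would decide the halting problem.
A function as in (b) would give such an algorithm by exhaustive search.
For (c), enumerate the upper bounds and the zero-error linear codes until some
bound exceeds some rate by less than $K+1$.
This would contradict (a) with $K+1$ in place of $K$.
\end{IEEEproof}

\begin{remark}[Other fields]
The same proof applies to $\F_q$-linear codes over any fixed finite field, with
packets in $\F_q^D$ and rates measured in $q$-ary units.
The polynomials $\phi_{t,j}$ remain binary, since they depend only on supports.
\myqed
\end{remark}


\section{Concluding remarks}
\label{sec:concl}

Group codes can be optimized exactly for particular channels, such as those in
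\cite{kst}.
We have shown that no general procedure does so, even approximately, for
memoryless channels with additive errors.

We have not settled whether the Shannon capacity of a graph, with arbitrary codes
allowed, is computable.
Linearity enters the converse only through Lemma \ref{lem:poly}.
A version of that lemma for arbitrary codes, with a loss of $o(D)$ bits per
packet that is effective and uniform in the block length, would prove
uncomputability by the same construction.
We do not know whether such a version holds.
It would also be interesting to find a single error set whose linear zero-error
capacity is a noncomputable real number.


\appendix

We prove here the two combinatorial lemmas used above.

\begin{IEEEproof}[Proof of Lemma \ref{lem:terms}]
For each label choose $M = \lceil h^{5/4} \rceil$ terms independently and
uniformly from $\Omega^d$.
All implied constants below are independent of $h$.
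A position occurs in $O(h^{1/4})$ terms on average, so (T1) holds with
probability $1 - o(1)$ by the Chernoff bound.

There are $e^{O(h \log h)}$ choices of the label, the sets $A_i$, and the graph
$\Gamma$ in (T2).
Fix one.
Call a term with this label a \emph{candidate} if it lies in $\prod_i A_i$ and
its sets $\Gamma(\omega_i)$ are pairwise disjoint.
This has probability at least $c^d - O(1/h)$.
Hence there are at least $c^d M/2$ candidates, except with probability
exponentially small in $M$.

Say that two terms \emph{clash} if the first two entries $\omega_1,\omega_2$ of
one have disjoint sets $\Gamma(\omega_1), \Gamma(\omega_2)$, and the other meets
both sets.
Since the degrees of $\Gamma$ are bounded, a random term clashes with any fixed
term with probability $O(h^{-2})$.
Suppose that at least $c^d M/2$ terms are involved in clashes.
Two-coloring a spanning forest of the clash graph gives a set $V$ of at least
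$c^d M/4$ terms, each clashing with a term outside $V$.
For a given $V$, conditioning on the terms outside it bounds the probability of
this event by $O(M/h^2)^{|V|}$.
There are $2^{O(M)}$ sets $V$ and $M/h^2 \to 0$, so the total probability is
again exponentially small in $M$.

Outside these two events, some candidate is involved in no clash, and it
satisfies (T2).
Since $M/(h \log h) \to \infty$, a union bound completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:haxell}]
Call a minimal set outside $\K$ a \emph{circuit}.
The condition on $o$ in the hypothesis says that no circuit contained in $Q + o$
contains $o$.
Let $I_0$ be a largest set of indices that has a transversal in $\K$, and suppose
that there is an index $i_0 \notin I_0$.

Consider a transversal $P \in \K$ of $I_0$ and options $o_1,\ldots,o_s$,
$s \geq 0$.
Define $B_l$ recursively as the set of elements of
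$P \setminus (B_1 \cup \cdots \cup B_{l-1})$ that lie in a circuit $C$ with
$o_l \in C \subseteq P \cup \{o_1,\ldots,o_l\}$.
Let $J_l$ consist of $i_0$ and the indices of the options in
$B_1 \cup \cdots \cup B_l$, and put
\[
  Q_l = \{o_1,\ldots,o_l\} \cup B_1 \cup \cdots \cup B_l .
\]
Call $(P; o_1,\ldots,o_s)$ a \emph{configuration} if $B_1,\ldots,B_{s-1}$ are
nonempty and, for each $l$, the option $o_l$ has its index in $J_{l-1}$, lies
outside $Q_{l-1}$, and belongs to no circuit contained in $Q_{l-1} + o_l$.
These conditions imply $o_l \notin P$ and $s \leq |I_0| + 1$.
Choose a configuration for which $(|B_1|,\ldots,|B_s|,\infty)$ is
lexicographically smallest.

If $s = 0$ or $B_s \neq \emptyset$, then $|Q_s| \leq 2|J_s|$.
The hypothesis supplies an option $o_{s+1}$, which gives a smaller configuration.
Hence $s \geq 1$ and $B_s = \emptyset$.
A circuit in $P \cup \{o_1,\ldots,o_s\}$ containing $o_s$ would now lie in
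$Q_{s-1} + o_s$, so there is none.
In particular, $P + o_s \in \K$.
By the maximality of $I_0$, the index of $o_s$ is not $i_0$.
It is therefore the index of some $p \in B_l$ with $l < s$.

Replace $p$ by $o_s$ in $P$, and keep only $o_1,\ldots,o_l$.
The relevant circuits are now the former ones that avoid $p$.
Thus $B_1,\ldots,B_{l-1}$ are unchanged, and $B_l$ is replaced by a subset of
$B_l \setminus \{p\}$.
This is a smaller configuration, a contradiction.
\end{IEEEproof}


\end{document}
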